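\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{mathrsfs}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\re}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ham}{\mathscr{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\err}{\mathfrak{e}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Topological mixing and dense orbits\\ for the unforced Kirchhoff equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the classical Kirchhoff equation for a string with fixed ends, with no external force, is topologically mixing on each of its energy surfaces. Any two states with the same energy are joined, up to an arbitrarily small error in the energy norm and in any sufficiently long time, by a solution with finitely many Fourier components. In particular, all but an arbitrarily small part of the energy can be moved from any simple mode to any other one.

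We deduce that a generic datum of given energy generates a unique global conservative solution, and that this solution is dense in its energy surface. Thus the Kirchhoff string satisfies the quasi-ergodic hypothesis at every energy, however small.

The same holds for a large class of operators with simple spectrum, and for every positive real analytic nonlinearity without critical points, except for those in the integrable family of Pohozaev, for which it is false.

\medskip
\noindent{\bf Mathematics Subject Classification 2020 (MSC2020):} 35L72, 35L90, 35B40, 37J46, 37K45.
\end{abstract}

\section{Introduction}

Given a positive self-adjoint operator $A$ on a real Hilbert space $H$, and a smooth function $m:[0,+\infty)\to(0,+\infty)$, we study the long time behavior of solutions to
\begin{equation}
u''(t)+m\left(|A^{1/2}u(t)|^{2}\right)Au(t)=0.
\label{K}
\end{equation}
The model case is Kirchhoff's string
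\begin{equation}
u_{tt}-\left(1+\int_{0}^{\pi}u_{x}^{2}\,dx\right)u_{xx}=0,
\qquad
u(t,0)=u(t,\pi)=0.
\label{string}
\end{equation}
Equation (\ref{K}) is a Hamiltonian system in the energy space $D(A^{1/2})\times H$, with energy
\[
\En(u,u'):=|u'|^{2}+M\left(|A^{1/2}u|^{2}\right),
\qquad
M(\sigma):=\int_{0}^{\sigma}m(s)\,ds.
\]
We ask whether anything other than the energy confines the motion.

\paragraph{\textmd{\textit{Existence results and conservation laws}}}

The Cauchy problem for (\ref{K}) is locally well-posed in $D(A^{3/4})\times D(A^{1/4})$, and solutions are global if the data are analytic or quasi-analytic (see~\cite{Bernstein,AP,Nishihara}). The energy is half a derivative too weak to continue local solutions, and for this reason much of the theory revolves around the way in which energy travels between frequencies. In the energy space itself, global solutions were constructed in~\cite{GG-gap} for data with large spectral gaps.

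The nonlinearities $m(\sigma)=(a+b\sigma)^{-2}$ are special. Pohozaev~\cite{Pohozaev} found a second conservation law for them, and the recent papers~\cite{BM,CKV,BHMP} show that this is the first sign of a complete integrable structure. In particular, Campos, Killip and Visan~\cite{CKV} found first integrals that are defined on the energy space and prevent the energy from escaping to high frequencies. Nothing similar was available for (\ref{string}).

\paragraph{\textmd{\textit{Simple modes and transfer of energy}}}

The span of any set of eigenvectors of $A$ is invariant for (\ref{K}). Solutions with a single Fourier component are periodic in time, and are called \emph{simple modes}. Within a system of two modes, they can be unstable when the energy is large, while they are stable when the energy is small (see~\cite{Dickey,CW,GG-stab}).

Ghisi and Gobbino~\cite{GG-road} asked whether the whole energy can pass from one simple mode to another. They proved that a heteroclinic connection between two simple modes leads to blow-up for a Kirchhoff equation with a smooth external force, and they raised the problem of obtaining a solution that visits higher and higher simple modes with no force at all. In the preprint~\cite{GG-billiards} they construct such a connection for one pair of close frequencies, and for a nonlinearity with two tall peaks designed to imitate a refracting billiard.

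For the classical nonlinearity, the known results at small amplitude point to a very rigid dynamics. Normal forms give long time bounds for small regular solutions (see~\cite{BH,LX}). Baldi, Giuliani, Guardia and Haus~\cite{BGGH} constructed solutions with chaotic-like exchanges between modes, but the resulting oscillations have small amplitude.

\paragraph{\textmd{\textit{Our result}}}

We show that, in the topology of the energy space, every transfer that is compatible with the conservation of energy does occur. Theorem~\ref{thm:mixing} states that any two nonempty open subsets of an energy surface are joined, in every sufficiently long time, by a solution of (\ref{K}) with finitely many Fourier components. Theorem~\ref{thm:dense} states that a generic point of the energy surface, in the sense of Baire, is the datum of a global solution whose orbit is dense in that surface.

There is no external force, no restriction on the size of the energy, and no need to design or perturb the nonlinearity. Both theorems apply to (\ref{string}). Among analytic nonlinearities without critical points, they fail exactly for those of Pohozaev (Corollary~\ref{cor:dichotomy}).

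\paragraph{\textmd{\textit{Overview of the technique}}}

Modes interact only through the scalar function $c(t)=m(|A^{1/2}u(t)|^{2})$, which we call the \emph{tension}. We use three modes with high frequency and small energy to steer the first $n$ modes through $c(t)$. There are three steps.
\begin{itemize}

\item First we regard $c(t)$ as a control. We show that corrections of size $\delta^{3}$ to a given tension law drive the first $n$ modes across their energy surface in a time that is polynomial in $1/\delta$ (Proposition~\ref{prop:plan}). Although the dynamics of these modes may be chaotic, the planned trajectory is only polynomially sensitive to errors in the primitive of $c(t)$ (Lemma~\ref{lemma:sensitivity}).

\item Then we build the controller. After averaging (Proposition~\ref{prop:nf}), two very fast modes with close frequencies and energy of order $\delta$ behave like a pendulum. A third mode, the \emph{clock}, forces this pendulum periodically and splits its separatrix. The pendulum can rest near its saddle or make an excursion, and the mean tension in the two cases differs by an amount of order $\delta^{2}$. To leading order, both the splitting and this difference are proportional to $(m^{-1/2})''$, which vanishes identically in Pohozaev's case (Lemma~\ref{lemma:homoclinic}).

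\item Finally, we choose between rest and excursion by feedback, so that the primitive of the true tension follows the planned one up to an arbitrarily high power of $\delta$. Each choice just selects a smaller arc in a fixed curve of initial data, and so the outcome is an exact solution of (\ref{K}).

\end{itemize}

Several ingredients have a history. The idea that the symbolic dynamics of a fast subsystem can guide slow variables is due to Gelfreich and Turaev~\cite{GT} and to Br\"annstr\"om and Gelfreich~\cite{BG} (see also~\cite{BDG}). Their results assume that the fast system has hyperbolic periodic orbits with transversal connections. Our fast system has a further action that is only almost conserved (compare~\cite{CFG}), and this is why all times must be polynomial. The use of an invariant volume to obtain controllability goes back to Lobry~\cite{Lobry}. The splitting is detected by the adiabatic Melnikov function (see~\cite{KW}). The normal form is an instance of one-phase averaging (see~\cite{Neishtadt}), and its first step plays the role of the diagonalization in~\cite{BH}.

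\paragraph{\textmd{\textit{Consequences}}}

The existence of a dense orbit on an energy surface is the classical \emph{quasi-ergodic hypothesis}. It is a topological form of the behavior that Fermi, Pasta, Ulam and Tsingou~\cite{FPU} looked for, and did not observe, in a discretized nonlinear string. For Kirchhoff's string it holds at all energies.

It follows that every continuous first integral of (\ref{string}) in the energy space is a function of the energy, and that every simple mode is orbitally unstable in that space. Moreover, a generic solution comes arbitrarily close to each simple mode with the same energy, so that almost all its energy reaches arbitrarily high frequencies. The journey through the simple modes envisaged in~\cite{GG-road} is therefore the typical behavior of finite energy solutions to the unforced equation. We stress that here it takes an infinite time, and that we make no claim about blow-up (see also Remark~\ref{rmk:reg}).

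\paragraph{\textmd{\textit{Structure of the paper}}}

Section~\ref{sec:statements} contains the assumptions, the results, and some comments. Section~\ref{sec:proofs} contains the proofs.

\section{Statements}\label{sec:statements}

We begin with the assumptions on the operator and on the nonlinearity.

\begin{defn}[Admissible operators]
The operator $A$ is \emph{admissible} if $H$ has an orthonormal basis $\{e_{k}\}_{k\geq 1}$ with $Ae_{k}=\lambda_{k}^{2}e_{k}$, where $0<\lambda_{1}<\lambda_{2}<\ldots$, $\lambda_{k}\to+\infty$, and
\begin{equation}
\lambda_{k+1}-\lambda_{k}=O\left(\lambda_{k}^{1-\theta}\right)
\qquad\text{for some }\theta\in(0,1].
\label{hp:gap}
\end{equation}
\end{defn}

\begin{defn}[Admissible nonlinearities]\label{defn:m}
Let $E>0$. A function $m:[0,+\infty)\to(0,+\infty)$ of class $C^{\infty}$ is \emph{admissible at energy $E$} if there exists $\sigma_{1}$ with $M(\sigma_{1})>E$ such that, in the interval $[0,\sigma_{1}]$, the function $m'$ has no zeros and the function $(m^{-1/2})''$ has at most finitely many zeros.
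\end{defn}

We endow $D(A^{1/2})\times H$ with the norm $(|A^{1/2}u|^{2}+|v|^{2})^{1/2}$, and we consider the energy surface
\[
\Sigma_{E}:=\left\{(u,v)\in D(A^{1/2})\times H:\ \En(u,v)=E\right\},
\]
which is a complete separable metric space.

\begin{defn}[Solutions]
A \emph{finite-mode solution} is a solution to (\ref{K}) with values in the span of finitely many vectors $e_{k}$. A \emph{weak solution} is a function $u$, locally bounded in $D(A^{1/2})$ and locally Lipschitz continuous in $H$, that solves (\ref{K}) in the sense of distributions. A \emph{conservative solution} is a weak solution for which $(u,u')$ is continuous in the energy space and has constant energy.
\end{defn}

Finite-mode solutions with energy $E<\sup M$ are global and smooth. In the case (\ref{string}) they are trigonometric polynomials in $x$, with coefficients analytic in $t$. The main result is the following.

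\begin{thm}[Topological mixing on every energy surface]\label{thm:mixing}
Let $A$ be admissible, let $E>0$, and let $m$ be admissible at energy $E$. Let $U$ and $V$ be nonempty open subsets of $\Sigma_{E}$.

Then there exists $T_{0}$ such that, for every $T\geq T_{0}$, equation (\ref{K}) has a finite-mode solution with
\[
(u(0),u'(0))\in U
\qquad\text{and}\qquad
(u(T),u'(T))\in V.
\]
\end{thm}

\begin{thm}[Generic solutions are dense]\label{thm:dense}
Under the same assumptions on $A$, $E$ and $m$, there exists a dense $G_{\delta}$ subset $\mathcal{G}$ of $\Sigma_{E}$ with the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item \emph{(Well-posedness).} For every datum in $\mathcal{G}$, equation (\ref{K}) has a conservative solution defined for all $t\in\re$. It is unique among weak solutions whose energy never exceeds $E$. It depends continuously on the datum in $\mathcal{G}$, uniformly on bounded time intervals.
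\item \emph{(Density).} For each of these solutions, and each $t_{0}\in\re$, both sets
\[
\{(u(t),u'(t)):t\geq t_{0}\}
\qquad\text{and}\qquad
\{(u(t),u'(t)):t\leq t_{0}\}
\]
are dense in $\Sigma_{E}$.
\end{enumerate}
\end{thm}

\begin{cor}[Integrable or mixing]\label{cor:dichotomy}
Let $A$ be admissible, and let $m:[0,+\infty)\to(0,+\infty)$ be real analytic with $m'\neq 0$ everywhere. Then exactly one of the following alternatives holds.
\begin{itemize}
\item We have $m(\sigma)=(a+b\sigma)^{-2}$ for some $a,b>0$. For every $E\in(0,\sup M)$ there is a nonconstant continuous first integral on $\Sigma_{E}$, and no conservative solution is dense.
\item The conclusions of Theorems~\ref{thm:mixing} and~\ref{thm:dense} hold for every $E\in(0,\sup M)$.
\end{itemize}
\end{cor}

Some comments are in order.

\begin{rmk}[Examples]
The function $m(\sigma)=(a+b\sigma)^{\gamma}$, with $a,b>0$, is admissible at every energy $E<\sup M$ unless $\gamma=0$ (the linear equation) or $\gamma=-2$ (Pohozaev's equation). For the string we have $\lambda_{k}=k$. For the Dirichlet Laplacian in a smooth bounded domain of any dimension, condition (\ref{hp:gap}) follows from Weyl's law with remainder, and the spectrum is simple if the domain is generic (see~\cite{Uhlenbeck}).
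\end{rmk}

\begin{rmk}[Multiple eigenvalues]
Simplicity of the spectrum is necessary. If $\lambda_{j}=\lambda_{k}$ with $j\neq k$, then $\langle u,e_{j}\rangle\langle u',e_{k}\rangle-\langle u,e_{k}\rangle\langle u',e_{j}\rangle$ is a continuous first integral. In this case the theorems apply to the invariant subspace obtained by choosing one eigenvector for each eigenvalue.
\end{rmk}

\begin{rmk}[Connections between simple modes]
Let us take for $U$ and $V$ two small balls centered at points of two simple modes. We obtain a solution that starts as close as we wish to the first one and ends as close as we wish to the second one. This is an approximate version of the heteroclinic connection of~\cite{GG-road}, valid for the classical nonlinearity, for all energies, and for all pairs of modes. It uses more than two modes, and hence it does not contradict the stability results of~\cite{Dickey,GG-stab}.
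\end{rmk}

\begin{rmk}[The role of the topology]\label{rmk:reg}
The three modes that we add in the proof are small in the energy space, but large in $D(A^{3/4})\times D(A^{1/4})$. So there is no conflict with the long time estimates for small regular data in~\cite{BH,LX}. The solutions of Theorem~\ref{thm:mixing} are smooth, but we do not know whether a dense orbit can be smooth. We also point out that Theorem~\ref{thm:dense} concerns category, and says nothing about ergodicity with respect to a measure.
\end{rmk}

\section{Proof of the main results}\label{sec:proofs}

\subsubsection*{Coordinates and first reduction}

Let us set $q_{k}:=\lambda_{k}\langle u,e_{k}\rangle$, $p_{k}:=\langle u',e_{k}\rangle$ and $z_{k}:=(q_{k},p_{k})$. The energy space becomes $\ell^{2}\times\ell^{2}$, and (\ref{K}) becomes
\[
q_{k}'=\lambda_{k}p_{k},
\qquad
p_{k}'=-\lambda_{k}c(t)q_{k},
\qquad
c(t):=m\Big(\sum\nolimits_{k}q_{k}(t)^{2}\Big).
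\]
We define $\sigma_{E}<\sigma_{1}$ by $M(\sigma_{E})=E$. When convenient, we extend $m$ smoothly to a left neighborhood of the origin.

Points with finitely many nonzero components are dense in $\Sigma_{E}$, as we see by truncating and rescaling. Hence, given $U$ and $V$, we can fix $n\geq 2$, two points $x^{0},x^{1}\in\Sigma_{E}$ supported on the first $n$ modes, and $r_{*}>0$, in such a way that $U$ and $V$ contain the balls of $\Sigma_{E}$ with radius $3r_{*}$ and centers $x^{0}$ and $x^{1}$. Let $B_{0},B_{1}\subseteq\re^{2n}$ be the open balls with the same centers and radius $r_{*}$.

Until the end of the proof of Theorem~\ref{thm:mixing}, the vector $x=(q,p)\in\re^{2n}$ collects the first $n$ modes, $\sigma:=|q|^{2}$, and $\Lambda:=\operatorname{diag}(\lambda_{1},\ldots,\lambda_{n})$. Whatever the other modes do, $x$ solves
\begin{equation}
q'=\Lambda p,
\qquad
p'=-c(t)\Lambda q.
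\label{lin}
\end{equation}

The construction depends on a small parameter $\delta$, which is chosen last and tends to $0$ as $T\to+\infty$. The constants denoted by $C$, and those implicit in $O(\cdot)$, never depend on $\delta$ or $T$.

\subsubsection*{Planning the tension}

Here we treat $c(t)$ in (\ref{lin}) as a control, which is required to stay close to a given function of $\sigma$.

\begin{prop}[Small controls in polynomial time]\label{prop:plan}
Let $W_{\delta}\in C^{\infty}([0,\sigma_{E}])$ be defined for small $\delta\geq 0$, with $W_{\delta}\to W_{0}$ in $C^{\infty}$ as $\delta\to 0$. Assume that $W_{0}'>0$, that $W_{0}(0)<E<W_{0}(\sigma_{E})$, and that $B_{0}$ and $B_{1}$ meet
\[
S_{0}:=\{x\in\re^{2n}:|p|^{2}+W_{0}(\sigma)=E\}.
\]

Then there exists an integer $K$ with the following property. For every small $\delta>0$ and every $T\geq\delta^{-K}$ there exist a piecewise continuous function $c_{*}$ on $[0,T+1]$, and a solution $x_{*}$ to (\ref{lin}) with coefficient $c_{*}$, such that $x_{*}(0)\in B_{0}$, $x_{*}(T)\in B_{1}$, and on $[0,T+1]$
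\begin{gather}
\left|c_{*}-W_{\delta}'(\sigma_{*})\right|+\left||p_{*}|^{2}+W_{\delta}(\sigma_{*})-E\right|\leq C\delta^{3},
\label{plan:close}
\\
|z_{*,k}|\geq\delta^{K}
\qquad\forall k\in\{1,\ldots,n\}.
\label{plan:below}
\end{gather}
\end{prop}

\begin{proof}
We set $\mu:=\delta^{3}$.

\paragraph{\textmd{\textit{A kink along every trajectory}}}

Consider (\ref{lin}) with $c=W_{0}'(\sigma)$ on the compact invariant hypersurface $S_{0}$. The function $\sigma(t)$ cannot be constant on an interval. Indeed, in that case $c$ would be constant, and each $q_{k}^{2}$ would be a constant plus a sinusoid of frequency $2\lambda_{k}\sqrt{c}$, whose amplitude vanishes only if $z_{k}=0$. These frequencies are distinct, so we would get $x=0\notin S_{0}$.

By compactness there exist positive numbers $v_{0},v_{1},\tau_{0}$ such that every trajectory satisfies $v_{0}\leq|\sigma'|\leq v_{1}$ in some subinterval of $[0,1]$ of length $\tau_{0}$. We can choose them so that this remains true for all potentials close enough to $W_{0}$ in $C^{2}$. We set $\ell:=v_{0}\tau_{0}/4$ and
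\[
\widehat{W}(\sigma):=W_{\delta}(\sigma)+\mu\sum_{i\geq 1}\max\{\sigma-i\ell,0\}^{3},
\qquad
S:=\{|p|^{2}+\widehat{W}(\sigma)=E\}.
\]
System (\ref{lin}) with $c=\widehat{W}'(\sigma)$ is given by a divergence free vector field of class $C^{1}$. Its flow $\phi_{t}$ on $S$ preserves the normalized Liouville measure $\nu$.

In the subinterval found above, $\sigma$ sweeps a segment of length at least $4\ell$. Hence for every trajectory on $S$ there is an interval $I\subseteq[0,1]$, with center $t_{0}$ and length $\ell/v_{1}$, in which $\sigma(t)$ is a positive multiple of $\ell$ exactly for $t=t_{0}$. On each half of $I$, the function $c(t)=\widehat{W}'(\sigma(t))$ is smooth, with uniform bounds on all derivatives. It is of class $C^{1}$ on $I$, and the jump of $c''$ at $t_{0}$ satisfies
\begin{equation}
|[c'']|=6\mu\,\sigma'(t_{0})^{2}\geq 6\mu v_{0}^{2}.
\label{jump}
\end{equation}

The radial projection from $S$ to the unit sphere is bi-Lipschitz, and it carries $\nu$ to a measure comparable with the area, uniformly for small $\delta$. So we can fix $\varkappa\in(0,1/3)$ with $\nu(B_{i}\cap S)\geq 3\varkappa$ for $i=0,1$, and then a small $r_{0}>0$ such that
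\[
\KK:=\{x\in S:|z_{k}|\geq r_{0}|x|\text{ for every }k\}
\]
satisfies $\nu(\KK)\geq 1-\varkappa$. The projection of $\KK$ on the sphere is a fixed manifold with corners, the product of a simplex and a torus. Hence $\KK$ is connected, and every ball with center in $\KK$ and small radius $d$ meets $\KK$ in a set of measure at least $d^{2n-1}/C$.

\paragraph{\textmd{\textit{Local controllability}}}

Let $x(t)$ be a trajectory of $\phi_{t}$ with $x(1)\in\KK$, and let $c(t)$ be its tension. For $v\in C^{0}([0,1])$, let $\mathcal{T}(v)$ be the value at time $1$ of the solution to (\ref{lin}) with coefficient $c(t)+v(t)$ and datum $x(0)$. We claim that
\begin{equation}
\{\mathcal{T}(v):\|v\|_{\infty}\leq\mu\}
\text{ contains the ball with center $x(1)$ and radius $d:=\mu^{K_{0}}$,}
\label{local}
\end{equation}
where the integer $K_{0}$ depends only on $n$.

Let $\mathcal{D}$ be the differential of $\mathcal{T}$ at $v=0$. Every linear functional of norm one on $\re^{2n}$ has the form $(Q,P)\mapsto\tilde{p}(1)\cdot Q-\tilde{q}(1)\cdot P$, where $(\tilde{q},\tilde{p})$ solves (\ref{lin}) with coefficient $c$ and has norm one at $t=1$. The linearized system is $Q'=\Lambda P$, $P'=-c\Lambda Q-v\Lambda q$, and along it $(\tilde{p}\cdot Q-\tilde{q}\cdot P)'=v\,\tilde{q}\cdot\Lambda q$. So the value of the functional on $\mathcal{D}v$ is $\int_{0}^{1}v\,\Phi_{0}\,dt$, where
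\[
y_{k}:=\lambda_{k}q_{k}\tilde{q}_{k},
\qquad
\Phi_{j}:=\sum_{k=1}^{n}\lambda_{k}^{2j}y_{k}.
\]
We estimate $a_{j}:=\max_{I}|\Phi_{j}|$ from below.

For some $k$, both $|z_{k}|$ and $|(\tilde{q}_{k},\tilde{p}_{k})|$ are at least $1/C$ on $[0,1]$. The functions $q_{k}$ and $\tilde{q}_{k}$ are bounded in $C^{2}$, and their derivatives are bounded away from zero where they are small. Thus the set where one of them is less than $\epsilon$ in modulus has measure $O(\epsilon)$, and so $\max_{I}|y_{k}|\geq 1/C$. Inverting a Vandermonde matrix, we find that $a_{j}\geq 1/C$ for some $j\leq n-1$.

Being a product of two solutions to $y''+\lambda_{k}^{2}cy=0$, the function $y_{k}$ satisfies $y_{k}'''=-4\lambda_{k}^{2}\sqrt{c}\,(\sqrt{c}\,y_{k})'$. Therefore
\[
\left(\sqrt{c}\,\Phi_{j+1}\right)'=-\frac{\Phi_{j}'''}{4\sqrt{c}}.
\]
On each half of $I$ the function $\Phi_{j}$ is bounded in $C^{8}$, and by interpolation its $C^{4}$ norm is at most $Ca_{j}^{1/2}$. Hence the first and second derivatives of $\sqrt{c}\,\Phi_{j+1}$ are bounded by $Ca_{j}^{1/2}$ on each half. On the other hand, $\Phi_{j+1}$ is of class $C^{2}$, so the jump of $(\sqrt{c}\,\Phi_{j+1})''$ at $t_{0}$ is $\Phi_{j+1}(t_{0})[c'']/(2\sqrt{c(t_{0})})$. By (\ref{jump}) this bounds $|\Phi_{j+1}(t_{0})|$, and after an integration we obtain
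\[
a_{j+1}\leq C\mu^{-1}a_{j}^{1/2}.
\]
It follows that $a_{0}\geq\mu^{2^{n}}/C$. Since $\Phi_{0}$ is uniformly Lipschitz continuous, for small $\mu$ we get $\int_{0}^{1}\Phi_{0}^{2}\,dt\geq\mu^{K_{1}}$, with $K_{1}:=3\cdot 2^{n}+1$.

This means that $\mathcal{D}\mathcal{D}^{*}\geq\mu^{K_{1}}$, where the adjoint is taken in $L^{2}$. So $\mathcal{D}^{*}(\mathcal{D}\mathcal{D}^{*})^{-1}:\re^{2n}\to C^{0}([0,1])$ is a right inverse of $\mathcal{D}$ with norm at most $C\mu^{-K_{1}}$. The composition of $\mathcal{T}$ with this right inverse has differential equal to the identity at the origin, and second derivatives bounded by $C\mu^{-2K_{1}}$ in the ball of radius $\mu^{2K_{1}+1}$. The contraction principle in that ball gives (\ref{local}) with $K_{0}:=2K_{1}+2$.

\paragraph{\textmd{\textit{Growth of the reachable set}}}

The set $\mathcal{N}:=\{x\in S:\min_{k}|z_{k}|<d^{n+1}\}$ is disjoint from $\KK$, and $\nu(\mathcal{N})\leq Cd^{2n+2}$. We define $\mathcal{R}_{0}:=B_{0}\cap\KK$ and
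\[
\mathcal{Q}_{j}:=\phi_{1}(\mathcal{R}_{j})\cap\KK,
\qquad
\mathcal{R}_{j+1}:=\left(\phi_{1}(\mathcal{R}_{j})\setminus\mathcal{N}\right)\cup
\{x\in\KK:\operatorname{dist}(x,\mathcal{Q}_{j})<d\}.
\]
We have $\nu(\mathcal{R}_{0})\geq 2\varkappa$. Assume that $\nu(\mathcal{R}_{j})>\varkappa$, so that $\mathcal{Q}_{j}$ is nonempty. If $\mathcal{R}_{j+1}$ does not contain $\KK$, then by connectedness some point of $\KK$ has distance exactly $d/2$ from $\mathcal{Q}_{j}$. The open ball of $\KK$ with this center and radius $d/2$ is contained in $\mathcal{R}_{j+1}$ and disjoint from $\phi_{1}(\mathcal{R}_{j})$. Since $\phi_{1}$ preserves $\nu$, in any case we obtain
\[
\nu(\mathcal{R}_{j+1})\geq\min\left\{\nu(\mathcal{R}_{j})+d^{2n},1-\varkappa\right\}.
\]
Thus $\nu(\mathcal{R}_{j})\geq 1-\varkappa$ for every $j\geq d^{-2n}$.

We define $K$ by $\delta^{K}=d^{2n+1}$. If $T\geq\delta^{-K}$, and $j$ is its integer part, then $\phi_{T-j}(\mathcal{R}_{j})$ meets $B_{1}$. By (\ref{local}), each point of $\mathcal{R}_{i+1}$ is reached in unit time from a point of $\mathcal{R}_{i}$, with a correction $\|v\|_{\infty}\leq\mu$. We concatenate $j$ such pieces, starting in $\mathcal{R}_{0}\subseteq B_{0}$, and then we follow the flow $\phi_{t}$, so as to be in $B_{1}$ at time $T$. Each piece stays within $C\mu$ of a trajectory of $\phi_{t}$, which proves (\ref{plan:close}). At the integer times up to $j$ we are outside $\mathcal{N}$, and $|z_{k}|$ changes by a bounded factor in bounded time, which proves (\ref{plan:below}).
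\end{proof}

The lower bound (\ref{plan:below}) makes the plan robust, because it rules out exponential growth in the linear system (\ref{lin}).

\begin{lemma}[Polynomial sensitivity]\label{lemma:sensitivity}
Let $c_{*}$ and $x_{*}$ be as in Proposition~\ref{prop:plan}. Let $x$ solve (\ref{lin}) with some coefficient $c$ in $[0,T']$, where $T'\leq T+1$, and set
\[
\Theta:=|x(0)-x_{*}(0)|+\max_{t\in[0,T']}\left|\int_{0}^{t}(c-c_{*})\right|.
\]
If $\Theta T^{2}\delta^{-2K}$ is small enough, then $|x-x_{*}|\leq C\Theta T^{2}\delta^{-2K}$ in $[0,T']$.
\end{lemma}

\begin{proof}
Fix $k$, set $z:=z_{*,k}$, and let $z^{\perp}$ be its rotation by $\pi/2$. We write any solution to the $k$-th block of (\ref{lin}) with coefficient $c_{*}$ in the form $\alpha z+\beta z^{\perp}/|z|^{2}$. Then $\beta$ is a Wronskian, and hence it is constant. Substituting in the equation we find $|\alpha'|\leq C|\beta|/|z|^{2}$. Since $\delta^{K}\leq|z|\leq C$, the propagator of the planned system between any two times has norm at most $CT\delta^{-2K}$.

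Now let $f(t):=\int_{0}^{t}(c-c_{*})$ and $\hat{p}:=p+f\Lambda q$. The pair $\hat{x}:=(q,\hat{p})$ solves
\[
q'=\Lambda\hat{p}-f\Lambda^{2}q,
\qquad
\hat{p}'=-c_{*}\Lambda q+f\Lambda^{2}(\hat{p}-f\Lambda q).
\]
Duhamel's formula gives $\max|\hat{x}-x_{*}|\leq C\Theta T^{2}\delta^{-2K}(1+\max|\hat{x}-x_{*}|)$, and the conclusion follows.
\end{proof}

\subsubsection*{The clock}

From now on a dot denotes the derivative with respect to a fast time $s$. For small $\delta\geq 0$ we set
\[
M_{\delta}:=M+\delta\sqrt{m}+\delta^{2}\,\frac{3m'}{16m},
\qquad
m_{\delta}:=M_{\delta}'.
\]
For a frozen value of $\sigma\in[0,\sigma_{E}]$, we consider the small oscillations of
\begin{equation}
\dot{q}_{0}=p_{0},
\qquad
\dot{p}_{0}=-m_{\delta}(\rho)q_{0},
\qquad
\rho:=\sigma+q_{0}^{2},
\label{clock}
\end{equation}
whose energy is $w:=p_{0}^{2}+M_{\delta}(\rho)-M_{\delta}(\sigma)$. Let $\bar{c}_{\delta}(\sigma,w)$ be the time average of $m_{\delta}(\rho)$ on the periodic orbit of energy $w$. Let $\chi_{\delta}(\sigma,q_{0},p_{0})$ be the solution to
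\begin{equation}
p_{0}\,\partial_{q_{0}}\chi_{\delta}-m_{\delta}(\rho)q_{0}\,\partial_{p_{0}}\chi_{\delta}=m_{\delta}(\rho)-\bar{c}_{\delta}(\sigma,w)
\label{chi}
\end{equation}
that vanishes on the half-line $\{q_{0}=0,\ p_{0}>0\}$.

Let us introduce the angle $\varphi$ such that $p_{0}=\sqrt{w}\cos\varphi$ and $\sin\varphi$ has the sign of $q_{0}$. Then $q_{0}^{2}$ and $\dot{\varphi}>0$ are smooth functions of $(\delta,\sigma,w\sin^{2}\varphi)$. Therefore $\bar{c}_{\delta}$ and $\chi_{\delta}/w$ are smooth functions of $(\delta,\sigma,w,\varphi)$ up to $w=0$. In particular,
\[
\bar{c}_{0}(\sigma,w)=m(\sigma)+O(w),
\qquad
q_{0}\,\partial_{p_{0}}\chi_{0}=O(w).
\]

For small $\eta>0$ we define $w_{0}$ and $W_{0}$ on $[0,\sigma_{E}]$ by
\begin{equation}
w_{0}'(\sigma)=\bar{c}_{0}(\sigma,w_{0}(\sigma))-m(\sigma),
\qquad
w_{0}(0)=\eta,
\qquad
W_{0}:=M+w_{0}.
\label{w0}
\end{equation}
By Gronwall's lemma, $w_{0}/\eta$ lies between two positive constants independent of $\eta$. Moreover $W_{0}'>0$ and $W_{0}(\sigma_{E})>E$. We fix $\eta$ so small that the following conditions hold.
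\begin{itemize}
\item[(C1)] We have $\eta<E$, and the hypersurface $S_{0}$ defined by $W_{0}$ meets $B_{0}$ and $B_{1}$.
\item[(C2)] For every $\sigma\in[0,\sigma_{E}]$, on the orbit of (\ref{clock}) with $\delta=0$ and $w=w_{0}(\sigma)$ we have $\rho<\sigma_{1}$, $|(q_{0},p_{0})|<r_{*}/2$ and $|q_{0}\,\partial_{p_{0}}\chi_{0}|<1/2$.
\item[(C3)] On each of these orbits, the minimum and the maximum of $\rho$ are not both zeros of $(m^{-1/2})''$.
\end{itemize}
The last condition can be met because there are only finitely many such zeros.

\subsubsection*{The pendulum and its two moves}

Let us set
\[
g:=\frac{m'}{4m^{3/2}}=-\frac{1}{2}\left(m^{-1/2}\right)'.
\]
Since $g$ does not vanish, we can fix a real number $\Delta\neq 0$ such that $g/\Delta>1$ in $[0,\sigma_{1}]$. For $\zeta=\alpha+i\beta$ in the unit disc we define
\[
G(\rho,\zeta):=\sqrt{m(\rho)}\left[\Delta|\zeta|^{2}-g(\rho)\left(1-|\zeta|^{2}\right)\beta^{2}\right].
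\]
Given $\sigma\in[0,\sigma_{E}]$, we let the clock move on the orbit in (C2), starting with $q_{0}=0$ and $p_{0}>0$. Given $R>0$, we consider the periodically forced system
\begin{equation}
\dot{\alpha}=\frac{R}{2}\,\partial_{\beta}G(\rho(s),\zeta),
\qquad
\dot{\beta}=-\frac{R}{2}\,\partial_{\alpha}G(\rho(s),\zeta).
\label{pendulum}
\end{equation}
The unit disc is invariant. We call $P_{\sigma}$ the map defined by (\ref{pendulum}) over one period of the clock. We will see in (\ref{key}) that the effect of the pendulum on the tension is measured by
\begin{equation}
F:=\left(1+q_{0}\,\partial_{p_{0}}\chi_{0}\right)\partial_{\rho}G-\left(\partial_{w}\bar{c}_{0}\right)G.
\label{F}
\end{equation}
This is a smooth function of $(\sigma,q_{0},p_{0},\zeta)$ near the orbits in (C2), and $|F|\leq C|\zeta|^{2}$.

\begin{lemma}[A homoclinic orbit that changes the tension]\label{lemma:homoclinic}
There exist $R>0$ and $I_{0}>0$ such that, for every $\sigma\in[0,\sigma_{E}]$, the origin is a hyperbolic fixed point of $P_{\sigma}$, and (\ref{pendulum}) has a transversal homoclinic solution along which
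\[
\left|\int_{\re}F\,ds\right|\geq I_{0}.
\]
\end{lemma}

\begin{proof}
Let us first freeze $\rho$. With $\hat{g}:=g(\rho)/\Delta>1$ we have
\[
G=\Delta\sqrt{m(\rho)}\left[\alpha^{2}(1+\hat{g}\beta^{2})-\beta^{2}(\hat{g}-1-\hat{g}\beta^{2})\right].
\]
The origin is a saddle. The set $\{G=0,\ \beta>0\}$ is a homoclinic loop, which lies in the open unit disc and crosses $\{\alpha=0\}$ transversally at the point with $\beta^{2}=1-1/\hat{g}$. Let $\zeta^{\rho}(\tau)$ be the corresponding solution in the time $\tau:=Rs$, with $\alpha(0)=0$. Since $G=0$ on the loop,
\[
\mathcal{M}(\rho):=\int_{\re}\partial_{\rho}G(\rho,\zeta^{\rho}(\tau))\,d\tau
=-\sqrt{m(\rho)}\,g'(\rho)\int_{\re}\left(1-|\zeta^{\rho}|^{2}\right)(\operatorname{Im}\zeta^{\rho})^{2}\,d\tau.
\]
So $\mathcal{M}$ vanishes exactly at the zeros of $(m^{-1/2})''$.

In the time $\tau$, system (\ref{pendulum}) is a slow-fast system whose slow variables are $\sigma$, which is constant, and the angle of the clock, which moves with speed $O(1/R)$. For $1/R=0$ the compact invariant manifold $\{\zeta=0\}$ is normally hyperbolic. By Fenichel's theorem~\cite{Fenichel} it remains so for small $1/R$, compact pieces of its stable and unstable manifolds are of class $C^{3}$ jointly with $1/R$ up to $1/R=0$, and the orbits on them decay at a uniform exponential rate in $\tau$. In particular the origin is hyperbolic for $P_{\sigma}$.

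Near the tip of the loop, these two manifolds cut $\{\alpha=0\}$ along two curves $\beta=\beta^{\mathrm{st}}(s)$ and $\beta=\beta^{\mathrm{un}}(s)$. Since $\partial_{\beta}G\neq 0$ there, the simple zeros of
\[
D(s):=G(\rho(s),i\beta^{\mathrm{un}}(s))-G(\rho(s),i\beta^{\mathrm{st}}(s))
\]
give transversal homoclinic solutions. Along solutions $dG/d\tau=R^{-1}\dot{\rho}\,\partial_{\rho}G$. We integrate this identity over the negative half-orbit on the unstable manifold, and over the positive half-orbit on the stable manifold. By dominated convergence,
\[
R\,D(s)\to\dot{\rho}(s)\,\mathcal{M}(\rho(s))
\qquad\text{as }R\to+\infty.
\]
The convergence is in $C^{1}$, uniformly in $\sigma$, because $D$ is of class $C^{3}$ in $(s,\sigma,1/R)$ and vanishes for $1/R=0$.

The function $\dot{\rho}=2q_{0}p_{0}$ has simple zeros at the minima and at the maxima of $\rho$. By (C3) and compactness, for every $\sigma$ we can choose one of these zeros $s_{0}$ so that $|\mathcal{M}(\rho(s_{0}))|$ is bounded from below independently of $\sigma$. Hence for large $R$ the function $D$ has a simple zero $s_{R}\to s_{0}$. The corresponding solution satisfies $\zeta(s_{R}+\tau/R)\to\zeta^{\rho(s_{0})}(\tau)$, with uniform exponential decay in $\tau$. Recalling that $G=0$ on the loop, we obtain
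\[
R\int_{\re}F\,ds\to\left(1+q_{0}\,\partial_{p_{0}}\chi_{0}\right)\Big|_{s=s_{0}}\mathcal{M}(\rho(s_{0})),
\]
uniformly in $\sigma$. By (C2) it is now enough to fix $R$ large.
\end{proof}

Near $\zeta=0$ we choose coordinates $(\xi,\upsilon)$, depending smoothly on $\sigma$, in which the local unstable and stable manifolds of $P_{\sigma}$ are $\{\upsilon=0\}$ and $\{\xi=0\}$. We fix a small square $Q:=[-a_{0},a_{0}]^{2}$ and $\vartheta\in(0,1)$, independent of $\sigma$, such that in $Q$ the map $P_{\sigma}$ multiplies $|\xi|$ by at least $1/\vartheta$, and $|\upsilon|$ by at most $\vartheta$.

We use the inclination lemma (see~\cite[Chapter~2]{PdM}) in the following form, valid if $a_{0}$ is small. Consider in $Q$ a $C^{1}$ graph with slope at most $1$ over a given neighborhood of $\xi=0$. For large $j$, its points whose first $j$ iterates stay in $Q$ form an arc, and $P_{\sigma}^{j}$ maps this arc onto a graph over $[-a_{0},a_{0}]$. As $j\to+\infty$, this graph tends to $\{\upsilon=0\}$ in $C^{1}$, and the derivative of the new $\xi$ with respect to the old one tends to infinity in modulus. Both limits are uniform with respect to the initial graph.

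Given $a\in(0,a_{0}/3)$, a \emph{horizontal curve} is a $C^{1}$ graph $\upsilon=f(\xi)$ over $[-a,a]$ with $|f|\leq a$ and $|f'|\leq 1$.

\begin{lemma}[Two moves]\label{lemma:moves}
There exist $a>0$, $I_{1}>0$, an integer $j_{\max}$, and a function $h\in C^{\infty}([0,\sigma_{E}])$ with the following property. For every $\sigma\in[0,\sigma_{E}]$, every horizontal curve, and each choice of the sign $\pm$, there exist a subarc of the curve and an integer $1\leq j\leq j_{\max}$ such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item $P_{\sigma}^{j}$ maps the subarc onto a graph over $[-2a,2a]$ with $|\upsilon|\leq a/2$ and slope at most $1/2$, and along the subarc it expands $\xi$ by a factor at least $4$;
\item every solution to (\ref{pendulum}) that starts on the subarc satisfies $\pm\int(F-h(\sigma))\,ds\geq I_{1}$, where the integral is taken over $j$ periods of the clock.
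\end{enumerate}
\end{lemma}

\begin{proof}
We first work with a fixed $\sigma$. We construct two moves that satisfy (1) with room to spare, namely with $3a$, $a/3$, $1/3$, $5$ instead of $2a$, $a/2$, $1/2$, $4$.

\paragraph{\textmd{\textit{Rest}}}

We iterate $j$ times inside $Q$, and we keep the points that end with $|\xi|\leq 3a$. By the inclination lemma, (1) holds for all large $j$. The $i$-th iterate satisfies $|\zeta|\leq C(\vartheta^{i}+\vartheta^{j-i})$. Hence $|\int F\,ds|\leq C$, with $C$ independent of $j$.

\paragraph{\textmd{\textit{Excursion}}}

Let $\mathcal{I}$ be the integral of $F$ along the homoclinic solution of Lemma~\ref{lemma:homoclinic}. Let $\zeta_{0}$ be a point of its orbit that lies on $\{\upsilon=0\}$, in the interior of $Q$. By transversality we can fix $j_{0}$ and a short segment of $\{\upsilon=0\}$ around $\zeta_{0}$ whose image under $P_{\sigma}^{j_{0}}$ lies in the interior of $Q$, and is a graph with slope less than $1/2$ that crosses $\{\xi=0\}$ at $P_{\sigma}^{j_{0}}(\zeta_{0})$.

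We iterate the horizontal curve $j$ times inside $Q$, and we keep the part that ends over this segment. Then we iterate $j_{0}$ times. Finally we iterate $j$ more times inside $Q$, and we keep the points that end with $|\xi|\leq 3a$. Two applications of the inclination lemma show that (1) holds for the resulting $2j+j_{0}$ iterates, provided that $j$ is large.

In the first and in the last block of $j$ iterates, the $i$-th point satisfies respectively
\[
|\zeta|\leq C(a\vartheta^{i}+\vartheta^{j-i})
\qquad\text{and}\qquad
|\zeta|\leq C(\vartheta^{i}+a\vartheta^{j-i}),
\]
with $C$ independent of $a$, $j$ and $\sigma$. So the first $\lfloor j/2\rfloor$ and the last $\lfloor j/2\rfloor$ periods contribute $O(a^{2}+\vartheta^{j})$ to $\int F\,ds$. As $j\to+\infty$, the point reached after the first block tends to $\zeta_{0}$, and by dominated convergence the contribution of the remaining periods tends to $\mathcal{I}$. All this is uniform with respect to the curve and to the point of the subarc.

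We fix $a$ small, independently of $\sigma$, and then $j$ large. Then $\int F\,ds$ has the sign of $\mathcal{I}$ and modulus at least $I_{0}/2$.

\paragraph{\textmd{\textit{Choice of $h$}}}

Let $s_{1}$ be the duration of the excursion, and let $h_{\sigma}:=\operatorname{sign}(\mathcal{I})\,I_{0}/(4s_{1})$. The quantity $\operatorname{sign}(\mathcal{I})\int(F-h_{\sigma})\,ds$ is at least $I_{0}/4$ for the excursion, and at most $-I_{0}/4$ for a sufficiently long rest, whose length we now fix.

Only finitely many iterates are involved. So these two moves satisfy (1) and (2), with the constant $h_{\sigma}$ and with $I_{1}:=I_{0}/8$, for all values of the parameter in a neighborhood of $\sigma$. We cover $[0,\sigma_{E}]$ with finitely many such neighborhoods, with constants $h_{i}$, and we set $h:=\sum_{i}\psi_{i}h_{i}$, where $\{\psi_{i}\}$ is a smooth partition of unity subordinate to the cover. At a given $\sigma$, among the indices with $\psi_{i}(\sigma)>0$, we use the move with sign $+$ of the largest $h_{i}$, and the move with sign $-$ of the smallest $h_{i}$.
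\end{proof}

\subsubsection*{Clock and pendulum inside the Kirchhoff equation}

We add to the first $n$ modes three further modes, whose frequencies $\Omega$, $N_{1}$, $N_{2}$ are elements of the sequence $\{\lambda_{k}\}$ of the form
\begin{equation}
\Omega=\frac{1}{\ep},
\qquad
N_{j}=\frac{R\,\Omega}{\delta}\,\omega_{j},
\qquad
\omega_{1}=1,
\qquad
\omega_{2}=1+\delta\Delta+\delta^{2}\tilde{\omega},
\label{freq}
\end{equation}
with $\ep\leq\delta^{4}$ and $|\tilde{\omega}|\leq 1$. We denote the coordinates of the first one by $(q_{0},p_{0})$, and those of the other two by $\sqrt{\delta\omega_{j}}\,(X_{j},Y_{j})$. We set $Z_{j}:=X_{j}+iY_{j}$, $L:=|Z_{1}|^{2}+|Z_{2}|^{2}$ and $s:=\Omega t$.

In order to keep track of the primitive of the tension, we add two auxiliary conjugate variables $b$ and $J$. We set $\rho:=b+\sigma+q_{0}^{2}$ and
\[
\Ham:=|p|^{2}+p_{0}^{2}+\delta\sum_{j=1}^{2}\omega_{j}Y_{j}^{2}+M\Big(\rho+\delta\sum_{j=1}^{2}\omega_{j}X_{j}^{2}\Big).
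\]
We use the constant Poisson structure in which the only nonzero brackets between coordinates are
\[
\{q_{k},p_{k}\}=\frac{\ep\lambda_{k}}{2},
\qquad
\{q_{0},p_{0}\}=\frac{1}{2},
\qquad
\{J,b\}=1,
\qquad
\{X_{j},Y_{j}\}=\frac{R}{2\delta^{2}}.
\]
The variable $b$ is constant. For $b=0$, the equations $\dot{f}=\{f,\Ham\}$ are exactly the Kirchhoff equation for our $n+3$ modes, together with $\dot{J}=c$, and $\Ham$ is the energy $\En$.

\begin{prop}[Normal form]\label{prop:nf}
Let $r\geq 3$ be an integer, and let us restrict $b$ to a neighborhood of $0$, and $(x,q_{0},p_{0},Z)$ to a bounded set. For small $\delta$ there exist new variables, denoted by the same letters, with the same Poisson brackets and with the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item The old and the new $b$ coincide. The old and the new variables differ by $O(\ep\delta^{2})$ in the case of $x$, and by $O(\delta^{2})$ in the case of $q_{0}$, $p_{0}$, $J$. The old $Z$ is bounded.
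\item In the new variables
\begin{equation}
\Ham=|p|^{2}+p_{0}^{2}+M(\rho)+\delta\sqrt{m(\rho)}\,L+\delta^{2}\Ham_{2}+\delta^{3}\Ham_{3}+\delta^{r+2}\Ham_{4},
\label{nf}
\end{equation}
where
\[
\Ham_{2}:=\Delta\sqrt{m(\rho)}\,|Z_{2}|^{2}+\frac{m'(\rho)}{16m(\rho)}\left(3L^{2}-4\left(\operatorname{Im}\overline{Z}_{1}Z_{2}\right)^{2}\right).
\]
The functions $\Ham_{3}$ and $\Ham_{4}$ do not depend on $J$, and are uniformly bounded together with each of their derivatives. The function $\Ham_{3}$ is invariant under the rotations $Z\mapsto e^{i\tau}Z$.
\end{enumerate}
\end{prop}

\begin{proof}
We regard $\ep$ and $\tilde{\omega}$ as independent bounded parameters. All the functions below are smooth in the variables and in $(\delta,\ep,\tilde{\omega})$, up to $\delta=0$, and we expand them in powers of $\delta$. All the changes of variables are time-one maps of Hamiltonians that do not depend on $J$.

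The first Hamiltonian is $-\delta^{2}(2R)^{-1}\log m(\rho)\,X\cdot Y$. Both $\rho$ and $X\cdot Y$ are constant along its flow. The time-one map multiplies $X$ by $m(\rho)^{-1/4}$ and $Y$ by $m(\rho)^{1/4}$. It adds to $p_{0}$ and to $J$ terms of the form $\delta^{2}X\cdot Y$ times a smooth function of $(b,q,q_{0})$, and it adds to $p$ similar terms with a further factor $\ep$. So $\Ham$ becomes the sum of the first four terms in (\ref{nf}) and of
\[
\delta^{2}\left(\Delta\sqrt{m(\rho)}\,|Z_{2}|^{2}+\frac{m'(\rho)}{2m(\rho)}|X|^{4}+f_{0}\,X\cdot Y\right)+O(\delta^{3}),
\]
where $f_{0}$ does not depend on $Z$.

Let $\langle\cdot\rangle$ denote the average over the rotations of $Z$. We have $\langle X\cdot Y\rangle=0$. From
\[
2|X|^{2}=L+\operatorname{Re}(Z_{1}^{2}+Z_{2}^{2}),
\qquad
|Z_{1}^{2}+Z_{2}^{2}|^{2}=L^{2}-4\left(\operatorname{Im}\overline{Z}_{1}Z_{2}\right)^{2},
\]
we obtain $8\langle|X|^{4}\rangle=3L^{2}-4(\operatorname{Im}\overline{Z}_{1}Z_{2})^{2}$. Hence the average of the coefficient of $\delta^{2}$ is $\Ham_{2}$.

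Now, for $j=2,\ldots,r+1$ in turn, let $f$ be the coefficient of $\delta^{j}$ in the current Hamiltonian. The operator $\Xi\mapsto\delta^{2}\{L,\Xi\}$ is $R$ times the derivative along the rotations. So there exists a smooth function $\Xi$, independent of $\delta$ and $J$, such that
\[
\sqrt{m(\rho)}\,\delta^{2}\{L,\Xi\}=\langle f\rangle-f.
\]
The time-one map of $\delta^{j+1}\Xi$ moves $Z$ by $O(\delta^{j-1})$, $x$ by $O(\ep\delta^{j+1})$, and $(q_{0},p_{0},J)$ by $O(\delta^{j+1})$. The term of order zero in $\Ham$ does not depend on $Z$, and $2j-1\geq j+1$. Therefore this map changes $\Ham$ by $\delta^{j}(\langle f\rangle-f)+O(\delta^{j+1})$. After the last step we have (\ref{nf}).
\end{proof}

From now on we use the new variables, with $b=0$. Where $Z_{1}\neq 0$ we write
\[
Z_{1}=\sqrt{L-|\zeta|^{2}}\,e^{i\psi},
\qquad
Z_{2}=\zeta e^{i\psi},
\qquad
\zeta=\alpha+i\beta,
\qquad
\psi\in\re.
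\]
Since $\sum_{j}dX_{j}\wedge dY_{j}=\frac{1}{2}dL\wedge d\psi+d\alpha\wedge d\beta$, we have $\{\alpha,\beta\}=R/(2\delta^{2})$ and $\{L,\psi\}=R/\delta^{2}$. The angle $\psi$ appears only in $\Ham_{4}$, and hence
\begin{equation}
\dot{L}=O(\delta^{r}),
\qquad
\dot{x}=O(\ep),
\qquad
\dot{\psi}=O(1/\delta).
\label{slow}
\end{equation}
For $L=1$ we have $\Ham_{2}=3m'/(16m)+G$. So, as long as $L=1+O(\delta^{3})$, it turns out that
\begin{equation}
\Ham=|p|^{2}+p_{0}^{2}+M_{\delta}(\rho)+\delta^{2}G(\rho,\zeta)+O(\delta^{3})
\label{energy}
\end{equation}
and, up to errors $O(\delta^{3})$,
\begin{equation}
\dot{q}_{0}=p_{0},
\qquad
\dot{p}_{0}=-\left(m_{\delta}(\rho)+\delta^{2}\partial_{\rho}G\right)q_{0},
\qquad
\dot{J}=m_{\delta}(\rho)+\delta^{2}\partial_{\rho}G.
\label{reduced}
\end{equation}

We consider the return map to the section $\{q_{0}=0,\ p_{0}>0\}$, including the time among the variables. As coordinates on the section we use $\zeta$ and
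\[
y:=\left(x,\ p_{0},\ L,\ \delta^{2}\psi,\ \delta J,\ \delta s\right).
\]
With these weights, the vector field of (\ref{nf}) is $O(\delta)$-close in $C^{1}$ to a limit field. Indeed, it does not depend on $J$ or $s$, and its derivatives with respect to $\delta^{2}\psi$ are $O(\delta^{r-2})$. For the limit field, $x$, $L$ and the last three components of $y$ are constant, the clock solves (\ref{clock}) with $\delta=0$, and $\zeta$ solves (\ref{pendulum}) with $\Ham_{2}$ instead of $G$. Therefore the return map has the form
\begin{equation}
(y,\zeta)\mapsto\left(y,P(\sigma,p_{0},L;\zeta)\right)+O(\delta)
\qquad\text{in }C^{1},
\label{return}
\end{equation}
where $P$ is smooth and coincides with $P_{\sigma}$ if $L=1$ and $p_{0}^{2}=w_{0}(\sigma)$. This holds uniformly for $(p_{0},L)$ near these values, for bounded $x$ with $\sigma\leq\sigma_{E}$, and for $\zeta$ in any given compact subset of the open unit disc.

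Given $\gamma\in(0,1)$, a \emph{standard curve} is a $C^{1}$ curve $(y(\xi),\zeta(\xi))$ in the section, defined for $\xi\in[-a,a]$, such that $|y'(\xi)|\leq\gamma$, and such that the coordinates of $\zeta(\xi)$ in the chart associated to $\sigma(\xi)$ are $(\xi,f(\xi))$, where $f$ defines a horizontal curve.

\begin{lemma}[The two moves for the Kirchhoff equation]\label{lemma:true-moves}
Let $\gamma$ be small enough, and then let $\delta$ be small enough. Consider a standard curve on which $\Ham=E$, $L=1+O(\delta)$ and $p_{0}^{2}=w_{0}(\sigma)+O(\delta)$.

Then, for each choice of the sign, there exist a subarc and an integer $1\leq j\leq j_{\max}$ such that the $j$-th iterate of the return map sends the subarc onto a standard curve, and along each of the corresponding solutions
\begin{equation}
\pm\int\left(F-h(\sigma)\right)ds\geq\frac{I_{1}}{2}.
\label{sign}
\end{equation}
\end{lemma}

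\begin{proof}
We apply Lemma~\ref{lemma:moves} to the horizontal curve $f$, with the value of $\sigma$ at $\xi=0$. It provides $j$ and a subinterval of $[-a,a]$. The corresponding solutions to (\ref{pendulum}) stay in a fixed compact subset of the open unit disc, because $j\leq j_{\max}$.

By (\ref{return}) and the bound on $y'$, the true solutions stay within $C(\gamma+\delta)$ of them, which proves (\ref{sign}). Moreover, their final coordinates $(\xi,\upsilon)$, as functions of the initial $\xi$, are within $C(\gamma+\delta)$ in $C^{1}$ of those given by Lemma~\ref{lemma:moves}. So the image contains a graph over $[-a,a]$ with $|\upsilon|\leq a$ and slope at most $1$, and $\xi$ is expanded by a factor at least $2$. The derivative of the final $y$ with respect to the initial $\xi$ is at most $\gamma+C\delta\leq 2\gamma$. Hence its derivative with respect to the final $\xi$ is at most $\gamma$.
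\end{proof}

\subsubsection*{Conclusion of the proof of Theorem~\ref{thm:mixing}}

\paragraph{\textmd{\textit{Definitions}}}

Let $h$ be the function of Lemma~\ref{lemma:moves}. We extend (\ref{w0}) by setting
\[
w_{\delta}'=\bar{c}_{\delta}(\sigma,w_{\delta})-m_{\delta}(\sigma)+\delta^{2}h(\sigma),
\qquad
w_{\delta}(0)=\eta,
\qquad
W_{\delta}:=M_{\delta}+w_{\delta}.
\]
These functions are smooth in $(\delta,\sigma)$, and
\begin{equation}
W_{\delta}'(\sigma)=\bar{c}_{\delta}(\sigma,w_{\delta}(\sigma))+\delta^{2}h(\sigma).
\label{Wdelta}
\end{equation}
Thanks to (C1) we can apply Proposition~\ref{prop:plan}, which provides an exponent $K$. We fix an integer $\kappa\geq\max\{4K+7,3/\theta\}$, we set $r:=\kappa+K+4$ in Proposition~\ref{prop:nf}, and we fix $\gamma$ as in Lemma~\ref{lemma:true-moves}.

Let $T$ be large, and let $\delta_{0}:=T^{-1/(K+1)}$. By (\ref{hp:gap}), every large number $\lambda$ is within $O(\lambda^{1-\theta})$ of some $\lambda_{k}$. Let $\Omega$ be the frequency closest to $\delta_{0}^{-\kappa}$, and let $N_{1}$ be the frequency closest to $R\Omega/\delta_{0}$. We set $\delta:=R\Omega/N_{1}$, and we let $N_{2}$ be the frequency closest to $N_{1}(1+\delta\Delta)$. Then $\delta/\delta_{0}\to 1$ as $T\to+\infty$. For large $T$ the three frequencies are distinct and greater than $\lambda_{n}$, they have the form (\ref{freq}), and
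\begin{equation}
\delta^{-K}\leq T\leq 2\delta^{-K-1},
\qquad
\delta^{\kappa}/2\leq\ep\leq 2\delta^{\kappa}.
\label{sizes}
\end{equation}
Let $c_{*}$ and $x_{*}$ be given by Proposition~\ref{prop:plan} for these values of $\delta$ and $T$.

We define a curve $\Gamma_{0}$ in the section by
\[
x=x_{*}(0),
\qquad
L=1,
\qquad
\psi=J=s=0,
\qquad
\upsilon=0,
\qquad
\xi\in[-a,a],
\]
with $p_{0}>0$ determined by $\Ham=E$. By (\ref{energy}) and (\ref{plan:close}) we have $p_{0}^{2}=w_{\delta}(\sigma)+O(\delta^{2})$, and the implicit function theorem gives $dp_{0}/d\xi=O(\delta^{2})$. So $\Gamma_{0}$ is a standard curve. For a solution that starts on $\Gamma_{0}$ we define the \emph{tracking error}
\[
\err(s):=J(s)-\int_{0}^{s}c_{*}(\ep s')\,ds'.
\]
Since $\delta J$ and $\delta s$ are components of $y$, and $c_{*}$ is bounded, there exists $C_{1}$ such that the oscillation of $\err$ on any standard curve is at most $C_{1}/\delta$.

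\paragraph{\textmd{\textit{Consequences of a bound on the tracking error}}}

Consider a solution that starts on $\Gamma_{0}$ and performs a sequence of moves, up to some time $s\leq\Omega(T+1)$. From (\ref{slow}) and (\ref{sizes}) we obtain
\begin{equation}
|L-1|\leq C\delta^{r}\,\Omega T\leq C\delta^{3}.
\label{L}
\end{equation}
Assume also that $|\err|\leq(C_{1}+2)/\delta$ up to that time. In the old variables $x$ solves (\ref{lin}), and $\dot{J}$ is the true tension. By statement~(1) of Proposition~\ref{prop:nf}, Lemma~\ref{lemma:sensitivity} applies with $\Theta\leq C\ep/\delta$. It gives
\begin{equation}
|x-x_{*}(\ep s)|\leq C\delta^{\kappa-1}\delta^{-4K-2}\leq C\delta^{4},
\label{track}
\end{equation}
both in the old and in the new variables. Now (\ref{energy}), (\ref{track}) and (\ref{plan:close}) show that the energy of the clock is
\begin{equation}
w=E-|p|^{2}-M_{\delta}(\sigma)-\delta^{2}G+O(\delta^{3})=w_{\delta}(\sigma)-\delta^{2}G+O(\delta^{3}).
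\label{w}
\end{equation}
From (\ref{reduced}), (\ref{chi}) and $\dot{\sigma}=O(\ep)$ we get
\[
\frac{d}{ds}\left(J-\chi_{\delta}\right)=\bar{c}_{\delta}(\sigma,w)+\delta^{2}\left(1+q_{0}\,\partial_{p_{0}}\chi_{0}\right)\partial_{\rho}G+O(\delta^{3}).
\]
On the other hand, (\ref{w}), (\ref{Wdelta}), (\ref{track}) and (\ref{plan:close}) give
\[
\bar{c}_{\delta}(\sigma,w)=c_{*}(\ep s)-\delta^{2}h(\sigma)-\delta^{2}\left(\partial_{w}\bar{c}_{0}\right)G+O(\delta^{3}).
\]
Recalling (\ref{F}), we arrive at the key identity
\begin{equation}
\frac{d}{ds}\left(\err-\chi_{\delta}\right)=\delta^{2}\left(F-h(\sigma)\right)+O(\delta^{3}).
\label{key}
\end{equation}
The function $\chi_{\delta}$ vanishes on the section. Hence by (\ref{sign}) the increment of $\err$ over a move has the sign chosen for that move, and its modulus is at most $C\delta^{2}$. None of the constants in this paragraph depends on the number of moves.

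\paragraph{\textmd{\textit{Feedback}}}

We construct standard curves $\Gamma_{0},\Gamma_{1},\ldots$ such that each point of $\Gamma_{i}$ is reached from $\Gamma_{0}$ after $i$ moves, with
\[
|\err|\leq\frac{C_{1}+2}{\delta}\ \text{ along the way},
\qquad\qquad
|\err|\leq\frac{C_{1}+1}{\delta}\ \text{ on }\Gamma_{i}.
\]
Suppose that $\Gamma_{i}$ has been constructed, and that $s<\Omega T$ at all its points. By (\ref{L}) and (\ref{w}) it satisfies the assumptions of Lemma~\ref{lemma:true-moves}. We perform the move with sign $-$ if $\err\geq 0$ at $\xi=0$, and the move with sign $+$ otherwise. We call $\Gamma_{i+1}$ the resulting standard curve.

The move has bounded duration, and $\dot{\err}$ is bounded. So during the move we still have $s\leq\Omega(T+1)$ and $|\err|\leq(C_{1}+2)/\delta$, and therefore (\ref{key}) is valid. Assume for example that the sign is $-$. Then
\[
-\frac{C_{1}}{\delta}\leq\err\leq\frac{C_{1}+1}{\delta}
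\qquad\text{on }\Gamma_{i},
\]
and the move decreases $\err$, by at most $C\delta^{2}$. So the required bound holds on $\Gamma_{i+1}$. The other case is symmetric.

\paragraph{\textmd{\textit{Arrival}}}

Each move lasts at least one period of the clock. Hence after finitely many moves some point of $\Gamma_{i}$ has $s\geq\Omega T$. In the original variables, the solution through this point is a solution to (\ref{K}) with $n+3$ modes and energy $E$.

By (\ref{track}), at times $t=0$ and $t=T$ its first $n$ modes are within $C\delta^{4}$ of $B_{0}$ and $B_{1}$, respectively. By (\ref{w}) and (C2), the norm of the clock mode is at most $r_{*}/2+C\delta$. The norm of the last two modes is $O(\sqrt{\delta})$. So, if $T$ is large enough, the solution is within $3r_{*}$ of $x^{0}$ at time $0$, and within $3r_{*}$ of $x^{1}$ at time $T$. This means that it starts in $U$ and ends in $V$.
\qed

\subsubsection*{Proof of Theorem~\ref{thm:dense}}

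From now on $x$ denotes a point of the whole energy space. The following estimate replaces the local theory, which does not reach this regularity.

\begin{lemma}[Stability of finite-mode solutions on bounded time intervals]\label{lemma:ws}
Let $\bar{x}$ be a finite-mode solution with energy $E$. There exists $C$ such that every weak solution $x$ whose energy never exceeds $E$ satisfies
\[
\|x(t)-\bar{x}(t)\|^{2}\leq Ce^{C|t|}\,\|x(0)-\bar{x}(0)\|.
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection on the modes of $\bar{x}$, and set $d:=\|\Pi x-\bar{x}\|$ and $\tau:=\|x-\Pi x\|^{2}$. Both are bounded. Since $m$ has a positive minimum in $[0,\sigma_{E}]$,
\[
\En(\Pi x)+\tau/C\leq\En(x)\leq E=\En(\bar{x}),
\]
and hence $\tau\leq Cd$. The two tensions therefore differ by at most $C(d+\tau)\leq Cd$. The equations for the finitely many modes of $\bar{x}$ now give $|d'|\leq Cd$ almost everywhere. We conclude by Gronwall's lemma, because $\|x-\bar{x}\|^{2}=d^{2}+\tau\leq Cd$.
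\end{proof}

Let $j\geq 1$. By Lemma~\ref{lemma:ws}, around every finite-mode point of $\Sigma_{E}$ there is an open ball of $\Sigma_{E}$ with the following property: any two weak solutions that start in this ball, and whose energy never exceeds $E$, are at distance at most $1/j$ for $|t|\leq j$, as long as they are defined. Let $\mathcal{O}_{j}$ be the union of these balls. The set $\mathcal{G}_{0}:=\bigcap_{j}\mathcal{O}_{j}$ is a dense $G_{\delta}$ that contains all finite-mode points.

Let us approximate a point of $\mathcal{G}_{0}$ by finite-mode points of $\Sigma_{E}$. The corresponding solutions are a Cauchy sequence in the energy space, uniformly on bounded time intervals, and their limit is a global conservative solution. Uniqueness and continuous dependence follow from the same property of the sets $\mathcal{O}_{j}$. This proves statement~(1) for all data in $\mathcal{G}_{0}$.

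Let $\{V_{i}\}$ be a countable base of nonempty open subsets of $\Sigma_{E}$. For every $i$ and $j$, consider the set of data in $\mathcal{G}_{0}$ whose solution lies in $V_{i}$ at some time $t>j$. It is open in $\mathcal{G}_{0}$ by continuous dependence, and it is dense by Theorem~\ref{thm:mixing}. Since (\ref{K}) is reversible, the same is true with $t<-j$. By Baire's theorem, the intersection $\mathcal{G}$ of all these sets is a dense $G_{\delta}$ subset of $\Sigma_{E}$, and it satisfies statement~(2).
\qed

\subsubsection*{Proof of Corollary~\ref{cor:dichotomy}}

If the analytic function $(m^{-1/2})''$ is not identically zero, then $m$ is admissible at every energy $E\in(0,\sup M)$, and the two theorems apply.

Otherwise $m(\sigma)=(a+b\sigma)^{-2}$ with $a,b>0$. In this case we use a variant of the first integral of~\cite{CKV}. On $\Sigma_{E}$ we consider the continuous functions
\[
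P_{1}:=\frac{a}{b}+\sum_{k}\frac{q_{k}^{2}}{1+\lambda_{k}^{2}},
\qquad
P_{2}:=E-\frac{1}{ab}-\sum_{k}\frac{p_{k}^{2}}{1+\lambda_{k}^{2}},
\qquad
P_{3}:=\sum_{k}\frac{\lambda_{k}q_{k}p_{k}}{1+\lambda_{k}^{2}}.
\]
Since $M(\sigma)+\sigma m(\sigma)=1/(ab)-(a/b)\,m(\sigma)$, along every conservative solution with energy $E$ we have
\[
P_{1}'=2P_{3},
\qquad
P_{2}'=2cP_{3},
\qquad
P_{3}'=P_{2}+cP_{1}.
\]
Hence $P_{1}P_{2}-P_{3}^{2}$ is conserved. It takes different values at the points $(0,\sqrt{E}\,e_{k})$ of $\Sigma_{E}$. So no conservative solution is dense, and the conclusions of both theorems fail.
\qed

\end{document}
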